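\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,parskip}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Os}{\Omega^{\mathrm{spin}}}
\newcommand{\Oc}{\Omega^{\mathrm{spin}^c}}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\Area}{Area}

\begin{document}

\title[The 2-systole beyond the K\"ahler setting]{The 2-systole and positive scalar curvature beyond the K\"ahler setting}
\author{Claude}
\date{Autonomous unpublished manuscript}

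\begin{abstract}
Sha proved that $\min_X\scal(g)\cdot\sys_2(g)\le24\pi$ for K\"ahler metrics of positive scalar curvature on compact complex surfaces. We determine the optimal constant over all Riemannian metrics on each of these surfaces: it is $8\pi$ if $X$ is non-rational and infinite if $X$ is rational. In particular, $\PP^2$ and $S^2\times S^2$ carry metrics with $\scal\ge1$ and arbitrarily large homological and spherical $2$-systoles. The same holds on every closed simply connected manifold of dimension at least five that admits positive scalar curvature and has torsion-free second homology, and hence on $\PP^n$ for all $n\ge2$. We also extend Sha's inequality, with its rigidity statement, to almost K\"ahler four-manifolds.
\end{abstract}

\maketitle

\section{Introduction}

The homological $2$-systole of a closed Riemannian manifold $(M,g)$ is
\[
\sys_2(g):=\inf\bigl\{\Area_g(Z)\ \big|\ Z\text{ an integral $2$-cycle},\ [Z]\ne0\in H_2(M;\ZZ)\bigr\}.
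\]
Positive scalar curvature (PSC) is expected to make a manifold small in two dimensions. One therefore asks when the invariant
\[
\sigma(M):=\sup\Bigl\{\min_M\scal(g)\cdot\sys_2(g)\ \Big|\ g\text{ a PSC metric on }M\Bigr\}
\]
is finite. The same question can be asked for the spherical $2$-systole, the least area of a non-contractible $2$-sphere. When $M$ is simply connected, this is at least $\sys_2(g)$ by the Hurewicz theorem.

In dimension three, Bray--Brendle--Neves \cite{BBN10} proved the sharp bound $8\pi$ for the spherical systole, and Stern \cite{Ste22} treated the homological one. Zhu \cite{Zhu20} obtained the same constant on $S^2\times T^{n-2}$ for $n\le7$. On $S^2\times S^2$, Richard \cite{Ric20} proved a bound for sufficiently stretched metrics.

For K\"ahler metrics much more is known. Sha \cite{Sha26} proved that a compact PSC K\"ahler surface, which is necessarily rational or ruled, satisfies
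\begin{equation}\label{eq:sha}
\min_X\scal(g)\cdot\sys_2(g)\le24\pi,
\end{equation}
with equality only for the Fubini--Study metric on $\PP^2$. (Sha uses the Chern scalar curvature $\frac12\scal$, for which the constant is $12\pi$.) Tsiamis \cite{Tsi26} extended this to all dimensions, and Sha--Wang \cite{SW26} refined the constant in terms of the rational dimension.

For general metrics, recent results concern the smaller \emph{stable} $2$-systole. Stryker \cite{Str26} bounded it on a class of spin manifolds including $S^2\times S^2$, and Cecchini--Hirsch--Zeidler \cite{CHZ26} found the sharp bound on $\PP^n$; see also \cite{Kum26,Tsi26}. Whether the $2$-systole itself is bounded on $S^2\times S^2$ and $\PP^n$ has remained open. We refer to \cite[Questions 6.2 and 6.3]{RZ23}, and to \cite[\S1]{Str26}, where a positive answer is anticipated. We show that the answer is negative, and we compute $\sigma$ for every surface to which \eqref{eq:sha} applies.

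\begin{theorem}\label{thm:surfaces}
Let $X$ be a rational or ruled compact complex surface, not necessarily minimal.
\begin{enumerate}[\normalfont(1)]
\item If $X$ is rational, then $\sigma(X)=\infty$. More generally, every connected sum of copies of $\PP^2$, $\overline{\PP}{}^2$ and $S^2\times S^2$ carries metrics with $\scal\ge1$ and arbitrarily large $2$-systole.
\item If $X$ is non-rational, then $\sigma(X)=8\pi$.
\end{enumerate}
\end{theorem}

The main content is (1). The upper bound in (2) is the slicing argument of Schoen--Yau \cite{SY79} and Zhu \cite{Zhu20}, and its optimality on blow-ups uses (1). The four-dimensional examples lead to a general result in higher dimensions.

\begin{theorem}\label{thm:high}
Let $M$ be a closed simply connected manifold of dimension $n\ge5$ with $H_2(M;\ZZ)$ torsion-free. If $M$ admits a PSC metric, then $\sigma(M)=\infty$.
\end{theorem}

Thus $\sigma(\PP^n)=\infty$ for every $n\ge2$. Whatever the constant, the K\"ahler hypothesis cannot be removed from the $2$-systole bounds of \cite{Sha26,Tsi26,SW26}, and the stable systole cannot be replaced by the systole in the bound of \cite{CHZ26} for $\PP^n$. We do not know whether the assumption on torsion in Theorem~\ref{thm:high} is necessary.

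On the other hand, \eqref{eq:sha} does not require integrability. Recall that $(X,\omega,J,g)$ is \emph{almost K\"ahler} if $\omega$ is symplectic, $J$ is a compatible almost complex structure and $g=\omega(\cdot,J\cdot)$.

\begin{theorem}\label{thm:AK}
Let $(X,\omega,J,g)$ be a closed connected almost K\"ahler four-manifold whose average scalar curvature $\bar s$ is positive. Then $X$ contains a non-constant $J$-holomorphic sphere $C$ with
\[
\bar s\cdot\Area_g(C)\le
\begin{cases}
24\pi&\text{if $X$ is diffeomorphic to $\PP^2$},\\
16\pi&\text{if $X$ is an $S^2$-bundle over $S^2$},\\
8\pi&\text{otherwise}.
\end{cases}
\]
In particular \eqref{eq:sha} holds, with equality if and only if $(X,J,g)$ is $\PP^2$ with a multiple of the Fubini--Study metric.
\end{theorem}

\subsection*{Idea of the proof}

Divide the unit sphere $S^5$ by a circle action with three large, pairwise coprime weights. The quotient is a weighted projective plane with $\scal\ge12$. It contains small nontrivial cycles, but they all pass through its singular points: a nontrivial cycle in the regular part has area at least $\pi$ times the smallest weight.

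Following Gromov--Lawson \cite{GL80}, we open each singular point into a cylinder over a lens space. These cylinders can be made arbitrarily long at no cost in scalar curvature, and a cycle of bounded area can then be cut along them. It remains to close up the ends without creating small homology classes. Doubling, followed by two surgeries, gives $S^2\times S^2$. When the weights are the squares of a Markov triple, the ends can be filled by rational homology balls, and the result is $\PP^2$ by Hacking--Prokhorov \cite{HP10}.

In higher dimensions, the same necks show that the property $\sigma=\infty$ is a matter of bordism. We pass from $\PP^2$ to $\PP^n$ through projective bundles, and then to the general case using Stolz's work \cite{Sto92,Sto94}.

\subsection*{Why the stable systole behaves differently}

A lens space neck obstructs a cycle only through a torsion class in the first homology of its cross-section. A suitable multiple of any homology class therefore avoids the necks, and the stable systole does not see their length. Our examples are scalar curvature counterparts of the systolic freedom of Katz--Suciu \cite{KS99}, where the volume is normalized instead.

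\subsection*{Organization of the paper}

Section~\ref{sec:prelim} contains the cutting and surgery lemmas. Theorem~\ref{thm:surfaces} is proved in Section~\ref{sec:four} and Theorem~\ref{thm:high} in Section~\ref{sec:high}. Section~\ref{sec:AK}, which is independent of the others, proves Theorem~\ref{thm:AK}.

\section{Preliminaries}\label{sec:prelim}

All manifolds are smooth and oriented. A \emph{cycle} is a compactly supported integral $2$-current without boundary, and its area is its mass. We need a relative version of $\sigma$.

\begin{definition}
Let $M$ be a closed manifold, possibly disconnected, and let $\phi$ be a finite family of classes in $H^2(M;\ZZ)$. Set
\[
\sys_2(g,\phi):=\inf\{\Area_g(Z)\mid\phi(Z)\ne0\},\qquad
\sigma(M,\phi):=\sup\{\sys_2(g,\phi)\mid\scal(g)>1\},
\]
where $\inf\emptyset=\infty$ and $\sup\emptyset=0$.
\end{definition}

By scaling, $\sigma(M,\phi)\ge\sigma(M)$, with equality if $H_2(M;\ZZ)$ is torsion-free and $\phi$ spans $H^2(M;\RR)$. Replacing $\phi$ by classes in its span does not decrease $\sigma(M,\phi)$. Integrating closed forms shows that $\sys_2(g,\phi)>0$ for every $g$. We omit pullbacks from the notation.

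\begin{lemma}\label{lem:elementary}
Let $(M,\phi)$ and $(N,\psi)$ be as above.
\begin{enumerate}[\normalfont(1)]
\item The invariant of the disjoint union is $\min\{\sigma(M,\phi),\sigma(N,\psi)\}$.
\item $\sigma(M\times N,(\phi,\psi))\ge\sigma(M,\phi)$.
\item If $E\to N$ is a bundle with closed fibre whose structure group preserves a PSC metric on the fibre, then $\sigma(E,\psi)=\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is clear. For (2) and (3), take a product or connection metric whose fibres over $N$ have $\scal>1$, and dilate the metric of $N$. The scalar curvature tends uniformly to that of the fibres, and the systole of $(N,\psi)$ tends to infinity. The claims follow because the projections do not increase area.
\end{proof}

\begin{lemma}[Cutting along a neck]\label{lem:cut}
Let $Y$ be a closed Riemannian manifold, possibly disconnected, and let $\Lambda,\delta>0$. The following holds for all large $T$. If $(M,g)$ contains the Riemannian product $Y\times[0,T]$ as a domain, then every cycle $Z$ in $M$ of area at most $\Lambda$ is the image of a cycle of area at most $\Lambda+\delta$ in the manifold obtained by cutting $M$ along some $Y\times\{t\}$.
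\end{lemma}

\begin{proof}
By the slicing inequality, for some $t\in(0,T)$ the slice of $Z$ in $Y\times\{t\}$ is an integral $1$-cycle of length at most $\Lambda/T$. For large $T$, the isoperimetric inequality of $Y$ shows that the slice bounds an integral current in $Y\times\{t\}$ of area at most $C_Y(\Lambda/T)^2$; see \cite[4.2.1, 4.4.2]{Fed69}. Cut $Z$ along $Y\times\{t\}$ and add this current, with opposite signs, on the two sides.
\end{proof}

We next recall the bending construction of Gromov--Lawson \cite{GL80}, keeping track of the lower bound for scalar curvature.

\begin{lemma}\label{lem:bend}
Let $(M,g)$ be closed with $\scal(g)>1$. Let $S\subset M$ be a closed submanifold of codimension $q\ge3$, with $\eps$-neighbourhood $U_\eps$. For arbitrarily small $\eps$, the manifold $M\setminus S$ has a complete metric $\hat g$ with $\scal(\hat g)>1$ such that:
\begin{enumerate}[\normalfont(1)]
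\item outside a compact set, $\hat g$ is the product $(\partial U_\eps,g|_{\partial U_\eps})\times[0,\infty)$;
\item the identity is homotopic to a $1$-Lipschitz map $(M\setminus S,\hat g)\to(M\setminus S,g)$.
\end{enumerate}
The same holds if $M$ is an orbifold of dimension $q\ge3$ with finite singular set $S$.
\end{lemma}

\begin{proof}
Let $(r(s),t(s))$ be a plane curve with $r'=-\cos\theta$, $t'=\sin\theta$ and $\kappa=\theta'\ge0$, which starts along the axis $t=0$. Consider the hypersurface of points $(x,t)\in M\times\RR$ for which $(\operatorname{dist}(x,S),t)$ lies on the curve. By the Gauss equation its scalar curvature is
\[
\scal(g)+\frac{(q-1)(q-2)+O(r)}{r^2}\sin^2\theta-\frac{2(q-1)+O(r)}{r}\,\kappa\sin\theta .
\]
For some $r_0>0$, this is at least $\scal(g)$ whenever $r\le r_0$ and $\kappa\le\sin\theta/(4r)$.

Near $r_0$, bend the curve through a positive angle so small that $\scal>1$ is preserved. Continue along a straight line until $r$ is as small as desired. Then take $\kappa=\sin\theta/(4r)$, cut off smoothly at both ends. Since $r\sin^4\theta$ is constant along solutions of this equation, $\theta$ reaches $\pi/2$ at a positive radius $\eps$. Continue vertically, and let $\hat g$ be the induced metric. The map in (2) is the projection to $M$. The construction uses only the distance to $S$, so it is equivariant in orbifold charts.
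\end{proof}

\begin{lemma}[Surgery]\label{lem:surgery}
Let $M'$ be obtained from $M$ by surgeries of codimension at least three. Let $\phi$ be a family of classes on the trace $\Xi$ of these surgeries. Then $\sigma(M',\phi)\ge\sigma(M,\phi)$.
\end{lemma}

\begin{proof}
It suffices to treat one surgery, on a sphere $S^k$ of codimension $q$. Suppose that $\scal(g)>1$ and $\sys_2(g,\phi)>\Lambda$, and apply Lemma~\ref{lem:bend}. As in \cite{GL80}, for small $\eps$ the metric on $\partial U_\eps$ is joined to the product metric on $S^k\times S^{q-1}(\eps)$ through metrics with $\scal\ge c\eps^{-2}$, where $c>0$ is fixed. Traversing this path slowly and attaching $D^{k+1}\times S^{q-1}(\eps)$ gives a cap with $\scal>1$. We attach the cap after a length $T$ of the cylindrical end, and obtain a metric on $M'$.

For large $T$, Lemma~\ref{lem:cut} writes each cycle of area at most $\Lambda$ as $Z_1+Z_2$. Here $Z_1$ lies in $(M\setminus S^k,\hat g)$ and has area less than $\sys_2(g,\phi)$, and $Z_2$ lies on the side of the cap. Lemma~\ref{lem:bend}(2) gives $\phi(Z_1)=0$. The cycle $Z_2$ bounds in the handle $D^{k+1}\times D^q\subset\Xi$, so $\phi(Z_2)=0$. Hence $\sigma(M',\phi)\ge\Lambda$.
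\end{proof}

\section{Proof of Theorem \ref{thm:surfaces}}\label{sec:four}

\subsection{Weighted projective planes}

Let $a_0,a_1,a_2\ge2$ be pairwise coprime integers, and put $\mu=\min_ja_j$. Let $S^1$ act on the unit sphere $S^5\subset\CC^3$ by $z_j\mapsto e^{ia_j\tau}z_j$. The action is free away from the three coordinate circles. Thus $P=\PP(a_0,a_1,a_2)=S^5/S^1$ is a Riemannian orbifold with three singular points. Write $P^*$ for its regular part, and $W$ for the complement of small open balls about the singular points. The boundary of $W$ consists of three lens spaces.

\begin{proposition}\label{prop:weighted}
The quotient metric on $P$ has $\scal\ge12$. Every cycle in $P^*$ that is nonzero in $H_2(P^*;\ZZ)$ has area at least $\pi\mu$. If $a_0+a_1+a_2$ is even, then $P^*$ is spin.
\end{proposition}

\begin{proof}
By O'Neill's formula the sectional curvatures of $P$ are at least $1$, so $\scal\ge12$.

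The complement of three circles in $S^5$ is $2$-connected. Hence $P^*$ is simply connected, and the Euler class $e$ of the circle bundle gives an isomorphism $H_2(P^*;\ZZ)\to\ZZ$. Write $z_j=x_j+iy_j$ and consider the invariant form
\[
\eta=\sum_{j=0}^2\frac{x_j\,dy_j-y_j\,dx_j}{a_j}.
\]
Its value on the generator of the action is $\sum_j|z_j|^2=1$, so it is a connection form. Therefore
\[
d\eta=\sum_{j=0}^2\frac{2}{a_j}\,dx_j\wedge dy_j
\]
descends to a form $F$ on $P^*$ representing $\pm2\pi e$. The form $d\eta$ has comass $2/\mu$ on $\CC^3$. Since horizontal lifts are isometric, $F$ has comass at most $2/\mu$. If $[Z]\ne0$, then
\[
2\pi\le\Bigl|\int_ZF\Bigr|\le\frac2\mu\Area(Z).
\]
Finally, $TP^*\oplus\RR^2\cong L^{a_0}\oplus L^{a_1}\oplus L^{a_2}$, where $L$ is the line bundle associated with the circle bundle. Hence $w_2(P^*)=(a_0+a_1+a_2)e\bmod2$.
\end{proof}

Fix $\Lambda<12\pi\mu$. Multiply the metric by a constant slightly less than $12$ and apply Lemma~\ref{lem:bend}. This gives a complete metric $\hat g$ on $P^*$, with three arbitrarily thin cylindrical ends, such that
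\begin{equation}\label{eq:block}
\scal(\hat g)>1,\qquad\inf\bigl\{\Area_{\hat g}(Z)\ \big|\ [Z]\ne0\in H_2(P^*;\ZZ)\bigr\}>\Lambda .
\end{equation}

\subsection{Rational surfaces}

\begin{proposition}\label{prop:quadric}
$\sigma(S^2\times S^2)=\infty$.
\end{proposition}

\begin{proof}
Take $(a_0,a_1,a_2)=(N-1,N,N+1)$ with $N\ge4$ even, so that $W$ is spin. Give the double $DW$ the metric obtained by truncating the ends of $\hat g$ far out and doubling. By Lemma~\ref{lem:cut} and \eqref{eq:block}, every cycle of area at most $\Lambda$ is a sum of two null-homologous cycles. Hence
\begin{equation}\label{eq:double}
\sigma(DW)\ge12\pi(N-1).
\end{equation}
We show that surgery on two circles turns $DW$ into $S^2\times S^2$.

The $2$-torus $T^3/S^1$ acts on $W$, and the map $(|z_0|^2,|z_1|^2,|z_2|^2)$ identifies the orbit space with a triangle with truncated corners. Over the edge $\{z_j=0\}$ the isotropy group is the image $C_j$ of the $j$-th factor of $T^3$. Elsewhere the action is free. The preimage of a collar of this edge is $S^1\times D^2\times[0,1]$, with $C_j$ rotating the disc.

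Remove the collars for $j=1,2$. The rest of the orbit space is a collar of the edge $\{z_0=0\}$, so its preimage is $S^1\times D^3$. Its fundamental group is
\[
\ZZ^3/\langle(a_0,a_1,a_2),(1,0,0)\rangle\cong\ZZ,\qquad(n_0,n_1,n_2)\mapsto a_2n_1-a_1n_2 .
\]
The orbits of $C_1$ and $C_2$ represent $a_2$ and $-a_1$. Each removed piece is attached along $S^1\times\partial D^2\times[0,1]$. Dividing its first factor into two arcs splits it into a $2$-handle, attached along an orbit of $C_j$, and a $3$-handle. Thus $W$ is obtained by attaching two $3$-handles to
\[
W'=(S^1\times D^3)\cup(\text{two $2$-handles}).
\]

In the five-manifold $W'\times[0,1]$, the two $2$-handles are attached to $S^1\times D^4$ along circles of coprime degrees $a_2$ and $-a_1$. Handle slides following the Euclidean algorithm change these degrees to $\pm1$ and $0$. Homotopic embedded circles in a four-manifold are isotopic, so the first $2$-handle cancels the $1$-handle. What remains is $D^5$ with one $2$-handle, which is a $D^3$-bundle over $S^2$. It is spin, hence trivial. Therefore $DW'=\partial(W'\times[0,1])\cong S^2\times S^2$.

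The two $3$-handles of $W\times[0,1]$ form a bordism $\Xi$ from $S^2\times S^2$ to $DW$. Read backwards, $\Xi$ is the trace of surgeries on two circles in $DW$. These two descriptions show that $H_2(S^2\times S^2;\RR)\to H_2(\Xi;\RR)$ is surjective and that $H_2(DW;\RR)\to H_2(\Xi;\RR)$ is injective. Since $b_2(DW)=2$ by Mayer--Vietoris, both maps are isomorphisms. So there is a family $\phi$ of integral classes on $\Xi$ whose restriction spans $H^2(S^2\times S^2;\RR)$. Lemma~\ref{lem:surgery} and \eqref{eq:double} give
\[
\sigma(S^2\times S^2)=\sigma(S^2\times S^2,\phi)\ge\sigma(DW,\phi)\ge12\pi(N-1),
\]
and $N$ is arbitrarily large.
\end{proof}

For $\PP^2$ we use \emph{Markov triples}, the solutions of $p_0^2+p_1^2+p_2^2=3p_0p_1p_2$ in positive integers. Their entries are pairwise coprime. Iterating $(p_0,p_1,p_2)\mapsto(p_1,p_2,3p_1p_2-p_0)$ from $(2,5,29)$ gives triples with $2\le p_0<p_1<p_2$ and $p_0\to\infty$. We need three known facts.

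\begin{enumerate}[(a)]
\item The surface $\PP(p_0^2,p_1^2,p_2^2)$ has singularities of type $\frac1{p^2}(1,pq-1)$ and has a $\mathbb Q$-Gorenstein smoothing to $\PP^2$ \cite{HP10}. Consequently
\[
\PP^2\cong W\cup B_0\cup B_1\cup B_2,
\]
where the Milnor fibres $B_j$ are rational homology balls.
\item The interior of each $B_j$ carries a Ricci-flat ALE metric, a free quotient of a Gibbons--Hawking metric \cite{Suv12}. On the end it differs from the flat cone over the lens space $\partial B_j$ by $O(r^{-4})$, with the corresponding decay of derivatives.
\item Every diffeomorphism between round three-dimensional lens spaces of equal radius is isotopic to an isometry. This combines the classification of lens spaces with \cite{Bon83}.
\end{enumerate}

\begin{lemma}\label{lem:cap}
For all small $\eps$, the manifold $B_j$ has a metric with $\scal>1$ that is a product near the boundary, with boundary a round lens space of radius $\eps$.
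\end{lemma}

\begin{proof}
Let $g_0$ be the metric in (b). Choose $R$ so large that $\Delta r^{-1}=-r^{-3}+O(r^{-7})<0$ for $r\ge R$. Let $\chi$ be smooth and concave, with $\chi(x)=x$ near $0$, $\chi'>0$ on $[0,1/R)$, and $\chi$ constant on $[1/R,\infty)$. Extend $u_0=\chi(1/r)$ by a constant over the compact core. Then $\Delta u_0\le0$, strictly where $r>R$.

By solving a Dirichlet problem on a larger domain and cutting off, choose a compactly supported function $v$ with $\Delta v<0$ on the complement of $\{r>2R\}$. For small $\delta>0$, the function $u=u_0+\delta v$ is positive and $\Delta u<0$ everywhere. Hence
\[
\scal(u^2g_0)=-6u^{-3}\Delta u>0 .
\]
Near infinity $u^2g_0=r^{-2}g_0$, which converges in $C^2$ to the cylinder over the unit round lens space. Interpolate to the cylinder far out, truncate, and multiply the metric by $\eps^2$.
\end{proof}

\begin{proposition}\label{prop:plane}
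$\sigma(\PP^2)=\infty$.
\end{proposition}

\begin{proof}
Take $a_j=p_j^2$ for a Markov triple as above, and let $\Lambda<12\pi p_0^2$. The cross-sections of the ends of $\hat g$ are small geodesic spheres in $P$. After rescaling to radius one, they are $C^2$-close to round lens spaces. Keep a length $T$ of each end, and then interpolate slowly to the round cross-section, preserving $\scal>1$. Attach the caps of Lemma~\ref{lem:cap}. By (a) and (c), the attaching isometries can be chosen so that the result is diffeomorphic to $\PP^2$.

Let $T$ be large and let $Z$ be a cycle of area at most $\Lambda$. Lemma~\ref{lem:cut} writes $Z$ as the sum of a cycle in $(P^*,\hat g)$ and cycles in the $B_j$. The first is null-homologous by \eqref{eq:block}, and the others are rationally null-homologous. Since $H_2(\PP^2;\ZZ)$ is torsion-free, $[Z]=0$. Hence $\sigma(\PP^2)\ge12\pi p_0^2$, and $p_0$ is arbitrarily large.
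\end{proof}

The triple $(2,5,29)$ already gives $\sigma(\PP^2)\ge48\pi$, twice the K\"ahler constant.

\begin{proof}[Proof of Theorem~\ref{thm:surfaces}(1)]
The invariant $\sigma$ does not depend on the orientation. A connected sum is a surgery on $S^0$, and all degree two classes extend over its trace. For four-manifolds with torsion-free $H_2$, Lemmas~\ref{lem:elementary}(1) and~\ref{lem:surgery} therefore give
\begin{equation}\label{eq:sum}
\sigma(M_1\#M_2)\ge\min\{\sigma(M_1),\sigma(M_2)\}.
\end{equation}
Now apply Propositions~\ref{prop:quadric} and~\ref{prop:plane}. Every rational surface is diffeomorphic to $S^2\times S^2$ or to some $\PP^2\#k\overline{\PP}{}^2$.
\end{proof}

\subsection{Non-rational ruled surfaces}

\begin{proof}[Proof of Theorem~\ref{thm:surfaces}(2)]
Write $X\cong X_0\#k\overline{\PP}{}^2$, where $X_0$ is an $S^2$-bundle over a surface $B$ of positive genus. Both such bundles have flat $SO(3)$-connections; for the nontrivial one, use the half-turns about two orthogonal axes as holonomy.

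Give $X_0$ a local product metric with unit round fibres, and dilate $B$. Then $\scal\to2$, and cycles of nonzero degree over $B$ become arbitrarily large. Any other nontrivial cycle is homologous to a nonzero multiple of the fibre. Its area is at least $4\pi$, because the vertical area form is closed and has comass one. Thus $\sigma(X_0)\ge8\pi$. By \eqref{eq:sum} and Proposition~\ref{prop:plane}, $\sigma(X)\ge8\pi$.

For the opposite inequality we follow \cite{SY79,Zhu20}. Let $g$ be a PSC metric on $X$. Choose $\alpha,\beta\in H^1(X;\ZZ)$ with $\alpha\cup\beta$ dual to the fibre. An area-minimizing hypersurface dual to $\alpha$ is smooth, and it has a component $N$ such that $\beta\cap[N]$ is nonzero in $H_2(X;\ZZ)$. Let $u>0$ be a first eigenfunction of the Jacobi operator of $N$. By stability and the Gauss equation, the metric $g|_N+u^2dt^2$ on $N\times S^1$ has scalar curvature at least $\scal(g)$.

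Minimize $\int u\,dA$ among surfaces in $N$ in the class $\beta\cap[N]$, and let $\Sigma$ be a component that is nonzero in $H_2(X;\ZZ)$. Then $\Sigma\times S^1$ is a stable minimal hypersurface in $N\times S^1$. Repeating the previous step gives a function $v>0$ on $\Sigma$ with
\[
\scal(g)\le\scal\bigl(g|_\Sigma+u^2dt^2+v^2d\tau^2\bigr)
=2K_\Sigma-\frac{2\Delta u}{u}-\frac{2\Delta v}{v}-2\langle\nabla\log u,\nabla\log v\rangle .
\]
After integration by parts, the last three terms contribute
\[
-2\int_\Sigma\bigl(|\nabla\log u|^2+|\nabla\log v|^2+\langle\nabla\log u,\nabla\log v\rangle\bigr)\le0 .
\]
Hence $\min_X\scal(g)\cdot\Area(\Sigma)\le4\pi\chi(\Sigma)\le8\pi$.
\end{proof}

\section{The 2-systole on simply connected manifolds}\label{sec:high}

\subsection{Reduction to bordism}

Let $K_b=(\PP^\infty)^b$. A representative $N$ of a class in $\Os_n(K_b)$ carries a family $\phi_N$ of $b$ classes in $H^2(N;\ZZ)$. For $\Oc_n(K_b)$, we let $\phi_N$ also include the first Chern class $c$ of the determinant line bundle.

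\begin{definition}
A class in one of these bordism groups is \emph{free} if it has representatives $N$ with $\sigma(N,\phi_N)$ arbitrarily large or infinite.
\end{definition}

By Lemma~\ref{lem:elementary}, the free classes form a subgroup, and the product of a free class with any class is free.

\begin{lemma}\label{lem:bordism}
Suppose that $M$ represents a free class and is simply connected of dimension $n\ge5$. If $H_2(M;\ZZ)$ is torsion-free and $\phi_M$ is a basis of $H^2(M;\ZZ)$, then $\sigma(M)=\infty$.
\end{lemma}

\begin{proof}
The structure map from $M$ to $B\mathrm{Spin}\times K_b$, respectively $B\mathrm{Spin}^c\times K_b$, is $2$-connected. In this situation the bordism theorem of Gromov--Lawson says that $M$ is obtained from any nonempty bordant manifold by surgeries of codimension at least three, with the structure extending over the trace; see \cite{GL80} and, for general tangential structures, \cite{EF21}. Apply Lemma~\ref{lem:surgery}.
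\end{proof}

\subsection{Projective bundles and projective spaces}

We write $h$ for the hyperplane class of a projective space.

\begin{lemma}\label{lem:bundle}
Let $L$ be a complex line bundle on a closed manifold $B$, with $c_1(L)$ in the span of $\phi$. Let $E=\PP(\CC^k\oplus L)$ with $k\ge1$, and let $\xi=c_1(\mathcal O_E(1))$. Then
\[
\sigma(E,(\phi,\xi))\ge\sigma(B,\phi).
\]
\end{lemma}

\begin{proof}
Let $g$ be a metric on $B$ with $\scal(g)>1$ and $\sys_2(g,\phi)>\Lambda$. Fix a unitary connection on $L$ and a number $R$ with $\pi R^2>\Lambda$. Write the unit round metric of $S^{2k-1}$ as $g_{\mathrm{FS}}+\vartheta^2$, where $\vartheta$ is the Hopf connection form. On $\PP^k$ we use a metric
\[
g_F=dr^2+f_1(r)^2g_{\mathrm{FS}}+f_2(r)^2\vartheta^2,
\]
where $r$ runs from a point to the opposite hyperplane through four intervals:
\begin{enumerate}[(i)]
\item $f_1=f_2$ is concave and increases from $0$ to $\eps$, closing smoothly at the point;
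\item $f_2=\eps$, and $f_1$ increases slowly from $\eps$ to $R$;
\item $f_1=R$ and $f_2=\eps$, on an interval of length $T$;
\item $f_1=R$, and $f_2$ is concave and decreases to $0$, closing smoothly at the hyperplane.
\end{enumerate}
If $k=1$, the term in $f_1$ is absent and $\scal(g_F)\ge0$ by concavity. If $k\ge2$, the level sets have scalar curvature $4k(k-1)f_1^{-2}-2(k-1)f_2^2f_1^{-4}$, which is positive because $f_2\le f_1$. So $\scal(g_F)\ge0$ on (iii), and on (ii) if $f_1$ varies slowly enough. On (i) the sectional curvature is nonnegative, and on (iv) the only additional term is $-2f_2''/f_2\ge0$.

The structure group $U(1)$ acts by the Hopf rotation, whose generator has length $f_2\le\eps$. By O'Neill's formula, the connection metric on $E$ has scalar curvature at least $\scal(g)-C\eps^2$, where $C$ depends only on the curvature of $L$. Fix $\eps$ so that this exceeds $1$, and then take $T$ large.

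Cutting in the interval (iii) divides $E$ into two pieces. They deformation retract, by $1$-Lipschitz maps, onto
\[
\PP(L)=(B,g)\qquad\text{and}\qquad\PP(\CC^k)=(B\times\PP^{k-1},\,g+R^2g_{\mathrm{FS}}).
\]
The class $\xi$ restricts to $-c_1(L)$ on the first and to $h$ on the second. So $\phi$ and $\xi$ vanish on cycles in either piece of area less than $\min\{\sys_2(g,\phi),\pi R^2\}$. By Lemma~\ref{lem:cut}, they vanish on all cycles in $E$ of area at most $\Lambda$.
\end{proof}

\begin{proposition}\label{prop:Pn}
$\sigma(\PP^n)=\infty$ for every $n\ge2$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:plane} we may assume $n\ge3$. Let $\widetilde X$ be the blow-up of $\PP^n$ along a linear subspace $S=\PP^{n-3}$. Projection from $S$ identifies $\widetilde X$ with $\PP(\CC^{n-2}\oplus\mathcal O(-1))\to\PP^2$. Hence $\sigma(\widetilde X)=\infty$ by Lemma~\ref{lem:bundle}.

Write $\PP^n=V\cup U$ and $\widetilde X=V\cup\widetilde U$, where $U$ is a tubular neighbourhood of $S$. The manifold $Q=U\cup(-\widetilde U)$ is a $\PP^3$-bundle over $S$ with structure group $U(3)$. By Lemma~\ref{lem:elementary}(3), $\sigma(Q,h)=\infty$, where $h$ is pulled back from $S$.

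Gluing $\widetilde X\times[0,1]$ to $Q\times[0,1]$ along $\widetilde U\times\{1\}$ gives a bordism $\Xi$ from $\widetilde X\sqcup Q$ to $\PP^n$. It is homotopy equivalent to the union of $V$, $U$ and $\widetilde U$ along their common boundary $Y$. The blow-down map therefore extends $h$ over $\Xi$. We have $c_1(\widetilde X)=(n+1)h-2D$, with $D$ the exceptional divisor, so $w_2(\Xi)=(n+1)h\bmod2$ on each of the three pieces. As $Y$ is simply connected, this identity holds on $\Xi$ by Mayer--Vietoris.

Thus $\Xi$ is a spin bordism over $K_1$ if $n$ is odd, and a spin$^c$ bordism with $c=h$ if $n$ is even. In both cases the class of $(\PP^n,h)$ is free, and Lemma~\ref{lem:bordism} applies.
\end{proof}

\subsection{The general case}

We use two theorems of Stolz.
\begin{enumerate}
\item[(S1)] A closed spin manifold of dimension $4j\ge8$ with vanishing $\hat A$-genus is spin bordant to a PSC manifold \cite{Sto92}. (In dimension four such a manifold is null-bordant.)
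\item[(S2)] Let $K$ be a CW complex. Every element of the kernel of $\Os_n(K)\to ko_n(K)$ has an odd multiple represented by an $\mathbb{HP}^2$-bundle with structure group $PSp(3)$, whose map to $K$ factors through the base \cite{Sto94}; see also \cite{KS93}.
\end{enumerate}
We also use the standard splitting
\begin{equation}\label{eq:split}
\Os_n(K_b)\cong\Os_n(K_{b-1})\oplus\Oc_{n-2}(K_{b-1}).
\end{equation}
The first component forgets the last cohomology class $x$. The second is a submanifold dual to $x$, with $c$ the restriction of $x$. In particular, $\Oc_n\cong\widetilde\Omega^{\mathrm{spin}}_{n+2}(\PP^\infty)$.

\begin{proposition}\label{prop:spinc}
For $n\ge3$ and $b\ge0$, every class in $\Oc_n(K_b)$ is free.
\end{proposition}

\begin{proof}
Let $A_k$ denote $\PP^k$ with $c=h$ for even $k$ and $c=2h$ for odd $k$. Let $X_9$ be the blow-up of $\PP^2$ at nine points, with $c=c_1$. The classes of $X_9$ and of $A_k$ for $k\ge2$ are free, by Theorem~\ref{thm:surfaces} and Proposition~\ref{prop:Pn}. We first take $b=0$. It suffices to show that each class has a free multiple by a power of $2$, and also a free odd multiple.

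\emph{Step 1: inverting $2$.} The image of $A_k$ in $H_{2k+2}(\PP^\infty;\ZZ)=\ZZ$ is $\int c^k$, a power of $2$. By the Atiyah--Hirzebruch spectral sequence, the $A_k$ generate $\Oc_*[\frac12]$ as a module over $\Os_*[\frac12]$. The latter ring is concentrated in degrees divisible by four. So we need only consider $N\times A_k$ with $N$ spin of dimension $4j$ and $k\le1$. Since $n\ge3$, we have $j\ge1$.

A $K3$ surface with $c=0$ is bordant to $2X_9$, because $\Oc_4$ is detected by the signature and $c^2$. Its class is therefore free. By (S1), the class $2^j[N]-\hat A(N)[K3]^j$ has a PSC representative with $c=0$, so it is free too. Hence $2^j[N\times A_k]$ is free.

\emph{Step 2: reduction of the index polynomial.} For a spin$^c$ manifold $N$ of dimension $n=2m$, put
\[
P_N(s)=\int_N\hat A(TN)\,e^{sc}.
\]
This polynomial is a bordism invariant and is multiplicative under products. Its monomials have degrees $d\le m$ with $d\equiv m\pmod2$. By the index theorem it takes integer values on $\frac12+\ZZ$. If $P_N$ has degree $d$ and leading coefficient $\ell/d!$, then
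\[
\ell=\sum_{i=0}^d(-1)^i\binom di P_N(s-i)\qquad\text{for every }s.
\]
Hence $\ell\in\ZZ$. If $d$ is odd, then $P_N$ is odd, and for $s=d/2$ the terms $i$ and $d-i$ coincide. So $\ell$ is even in this case.

We have $P_{X_9}=1$ and $P_{A_1}=2s$. For even $k$, the leading term of $P_{A_k}$ is $s^k/k!$. Put $j=(m-d)/2$, and replace $[N]$ by
\[
[N]-\ell\,[A_d\times X_9^j]\quad(d\text{ even}),\qquad
d\,[N]-\tfrac\ell2\,[A_{d-1}\times A_1\times X_9^j]\quad(d\text{ odd}).
\]
This cancels the leading term. The subtracted class is free, because either $j\ge1$ or $d=m\ge2$. By induction, an odd multiple of $[N]$ differs by a free class from a class whose polynomial vanishes.

\emph{Step 3: the remaining classes.} Suppose that $n$ is odd or that $P_N=0$. Let $[N',x]\in\widetilde\Omega^{\mathrm{spin}}_{n+2}(\PP^\infty)$ correspond to $[N]$. We claim that its image in $\widetilde{ko}_{n+2}(\PP^\infty)$ is zero.

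Since $Sq^2h^{2i-1}=h^{2i}$, the quotient $\PP^{2i}/\PP^{2i-2}$ is stably equivalent to $\Sigma^{4i-4}\PP^2$. By Wood's theorem, $ko\wedge\PP^2\simeq\Sigma^2ku$. It follows that $\widetilde{ko}_*(\PP^\infty)$ is torsion-free and vanishes in odd degrees. In even degrees it is therefore detected by the rational numbers $\int_{N'}\hat A(TN')x^i$ with $i\ge1$. Put $I(t)=\int_{N'}\hat A(TN')e^{tx}$. Then
\[
P_N(s)=\int_{N'}\hat A(TN')\,e^{sx}\,2\sinh(x/2)=I(s+\tfrac12)-I(s-\tfrac12).
\]
If $P_N=0$, the polynomial $I$ is constant, which proves the claim.

By (S2), an odd multiple of $[N',x]$ is represented by an $\mathbb{HP}^2$-bundle with $x$ pulled back from the base. Restrict the bundle to a submanifold of the base dual to $x$. This represents the same odd multiple of $[N]$ by an $\mathbb{HP}^2$-bundle with $c$ pulled back from the base. That class is free by Lemma~\ref{lem:elementary}(3), which completes the case $b=0$.

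\emph{Step 4: arbitrary $b$.} By the Atiyah--Hirzebruch spectral sequence, $\Oc_n(K_b)$ is generated by products $N\times A_{k_1}\times\dots\times A_{k_b}$, mapped to $K_b$ by the hyperplane classes. Such a class is free if $\dim N\ge3$ or if some $k_i\ge2$. Now $\Oc_0=\ZZ$, $\Oc_1=0$ and $\Oc_2=\ZZ[A_1]$. So in the remaining cases the class is a multiple of a product of at least two copies of $S^2$. It is then free by Proposition~\ref{prop:quadric} and Lemma~\ref{lem:elementary}(2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:high}]
Suppose first that $M$ is not spin. Since $H_2(M;\ZZ)$ is torsion-free, there is a basis $c,x_1,\dots,x_b$ of $H^2(M;\ZZ)$ with $c\equiv w_2(M)\pmod2$. It defines a class in $\Oc_n(K_b)$, and we conclude by Proposition~\ref{prop:spinc} and Lemma~\ref{lem:bordism}.

Now let $M$ be spin. We claim that the second summand in \eqref{eq:split} consists of free classes. Let $B$ represent a class in $\Oc_{n-2}(K_{b-1})$, with determinant line bundle $L$. Since $n-2\ge3$, we may take $\sigma(B,\phi_B)$ as large as we wish. The manifold $E=\PP(\CC\oplus L)$ bounds the disc bundle of $L\oplus\RR$, which is spin and maps to $K_{b-1}$. Let $x\in H^2(E;\ZZ)$ be dual to the section with normal bundle $L$. Then $(E,x)$ corresponds to $(0,[B])$ under \eqref{eq:split}. The class $x$ lies in the span of $\xi$ and $c_1(L)$, so Lemma~\ref{lem:bundle} proves the claim.

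A basis of $H^2(M;\ZZ)$ defines a class in $\Os_n(K_b)$. By the claim and induction on $b$, it differs by a free class from the class of $M$ with the constant map. The latter is free, because $M$ is PSC and so $\sigma(M,0)=\infty$. Lemma~\ref{lem:bordism} completes the proof.
\end{proof}

\section{Systolic inequality on almost K\"ahler four-manifolds}\label{sec:AK}

We follow the intersection-theoretic approach of \cite{Sha26}, with $J$-holomorphic spheres in place of algebraic curves. Write $\alpha=[\omega]$. Blair's formula \cite{Bla91} states that
\[
\int_X\tfrac12(\scal+\scal^*)\,dV_g=4\pi\,c_1\cdot\alpha .
\]
Here the $*$-scalar curvature satisfies $\scal^*\ge\scal$, with equality everywhere exactly when $(g,J)$ is K\"ahler. The volume of $X$ is $\alpha^2/2$, so
\begin{equation}\label{eq:blair}
\bar s\le8\pi\,\frac{c_1\cdot\alpha}{\alpha^2},
\end{equation}
with equality only in the K\"ahler case.

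We use the following facts about closed symplectic four-manifolds; see the survey \cite{MS96}.
\begin{enumerate}[(a)]
\item If $c_1\cdot\alpha>0$, then $(X,\omega)$ is rational or ruled \cite{Liu96,OO96}. More precisely, it is $S^2\times S^2$ with a product form, or a blow-up at $k\ge0$ points of $\PP^2$ or of a symplectic $S^2$-bundle over a surface of genus $\gamma\ge1$.
\item The class of an embedded symplectic sphere of self-intersection at least $-1$ is represented by a union of $J$-holomorphic spheres, for every compatible $J$ \cite{Gro85,McD90}.
\item For a blow-up of $\PP^2$, write $c_1=3H-\sum_iE_i$ and $\alpha=\nu H-\sum_it_iE_i$. If $k\ge3$, the presentation as a blow-up can be chosen so that $t_1\ge\dots\ge t_k>0$ and $t_1+t_2+t_3\le\nu$ \cite{KK17}.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:AK}]
By \eqref{eq:blair} we have $c_1\cdot\alpha>0$, so (a) applies. The area of a $J$-holomorphic curve is its symplectic area. By (b) and \eqref{eq:blair}, it suffices to find a line, fibre or exceptional class of symplectic area $m$ such that
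\[
m\,c_1\cdot\alpha\le\lambda\,\alpha^2,
\]
where $\lambda=3,2,1$ in the three cases of the theorem.

On $\PP^2$, a line gives equality with $\lambda=3$. On $S^2\times S^2$ with factors of areas $m\le m'$, we have $m\,c_1\cdot\alpha=2m(m+m')\le4mm'=2\alpha^2$.

For the blow-up of $\PP^2$ at one point, let $t$ and $f$ be the areas of $E_1$ and $H-E_1$, and put $m=\min\{t,f\}$. Then
\[
m\,c_1\cdot\alpha=m(3f+2t)\le2f^2+3ft\le2f(f+2t)=2\alpha^2 .
\]
For two points, let $t_0=\nu-t_1-t_2$ be the area of the exceptional class $H-E_1-E_2$, and put $m=\min\{t_0,t_1,t_2\}$. The class
\[
\alpha-mc_1=(t_0-m)H+(t_1-m)(H-E_1)+(t_2-m)(H-E_2)
\]
pairs nonnegatively with $\alpha$, as required. For $k\ge3$ points, use (c) and put $m=t_k$. Then
\begin{align*}
\alpha-mc_1={}&(\nu-t_1-t_2-t_3)H+(t_1-t_2)(H-E_1)+(t_2-t_3)(2H-E_1-E_2)\\
&+\sum_{j=3}^{k-1}(t_j-t_{j+1})(3H-E_1-\dots-E_j).
\end{align*}
All coefficients are nonnegative. Each class on the right pairs positively with $\alpha$; for those in the last sum, the pairing is at least $c_1\cdot\alpha$. Hence $m\,c_1\cdot\alpha\le\alpha^2$.

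In the non-rational case, let $m$ be the area of the fibre class $F$ and $t_i$ that of $E_i$. Both $E_i$ and $F-E_i$ are exceptional classes, so $0<t_i<m$. The cohomological identity of \cite[\S4.2]{Sha26} gives
\[
m\,c_1\cdot\alpha-\alpha^2=(2-2\gamma)m^2-\sum_it_i(m-t_i)\le0 .
\]

A non-constant $J$-holomorphic sphere is homologically nontrivial, so \eqref{eq:sha} follows. If equality holds in \eqref{eq:sha}, then $X$ is diffeomorphic to $\PP^2$, the scalar curvature is constant, and \eqref{eq:blair} is an equality. Thus $g$ is K\"ahler with harmonic Ricci form. Since $b_2(X)=1$, it is K\"ahler--Einstein with positive constant. So $(X,J)$ is a del Pezzo surface with $b_2=1$, namely $\PP^2$, and $g$ is a Fubini--Study metric up to scale by \cite{BM87}. Conversely, the Fubini--Study metric with $\scal=24$ has $\sys_2=\pi$.
\end{proof}

\end{document}
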